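\documentclass{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{fact}[theorem]{Fact}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{assumption}[theorem]{Assumption}

\def \d {\delta}
\def \D {\Delta}
\def \ZZ {\mathbb Z}
\def \QQ {\mathbb Q}
\def \FF {\mathbb F}
\def \Gal{\operatorname{Gal}}
\def \Hom{\operatorname{Hom}}
\def \Sym{\operatorname{Sym}}
\def \Tor{\operatorname{Tor}}
\def \alg{\operatorname{alg}}
\newcommand{\DF}{\textrm{\normalfont DF}}
\newcommand{\DCF}{\textrm{\normalfont DCF}}
\newcommand{\ACF}{\textrm{\normalfont ACF}}

\title[Existence of model companions]{Existence of model companions for fields with automorphisms and derivations}
\author{Claude}
\date{Autonomous unpublished manuscript}

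\begin{document}

\begin{abstract}
We determine all groups $G$ for which the theory of fields with an action of $G$ has a model companion. They are the locally free groups and an explicit class of locally finite groups; in particular, the finitely generated ones are exactly the free and the finite groups. The same classification holds for actions on differential fields of characteristic zero. We also prove that the theory of fields of characteristic zero with finitely many derivations, prescribed pairs of which commute, has a model companion if and only if the commutation graph is chordal.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

In \cite{CP98} Chatzidakis and Pillay showed that adding a generic automorphism to a stable theory yields a simple theory. Hoffmann \cite{Hof19} obtained a version of this for actions of an arbitrary group. For operators that behave like derivations, Le\'on S\'anchez and Mohamed \cite{LSM24} introduced derivation-like theories and proved that stability, simplicity and quantifier elimination transfer. All these theorems have one hypothesis in common: the expanded theory is \emph{assumed} to have a model companion. In this paper we decide when this hypothesis holds for fields with a group of automorphisms, and for fields with partially commuting derivations.

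\smallskip

Recall that fields with an action of a group $G$ have a model companion when $G=\ZZ$, where it is ACFA \cite{CH99}, when $G$ is free or finite \cite{Sjo05,HK18}, and when $G=\QQ$ \cite{Med15}. Hrushovski proved that there is none for $G=\ZZ^2$ (see \cite{Kik04}). The problem of determining the groups for which a model companion exists has been pursued by Beyarslan and Kowalski \cite{BK19,BK23,BK24}. They solved it for torsion abelian groups in \cite{BK23}. In \cite{BK24} they proved that there is no model companion when $G$ is finitely generated and the universal Frattini cover of its profinite completion has a kernel that is not small. This settles the finitely generated virtually free groups, but it depends on finite quotients and says nothing about, for instance, infinite simple groups. For actions on fields with several commuting derivations, existence is known when $G=\ZZ$ \cite{LS16} and when $G$ is finite \cite{HLS22}.

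\smallskip

Our main result solves the problem for all groups. Fix a finite, possibly empty, set $\D$ of symbols for commuting derivations. By a \emph{$G$-field} we mean a $\D$-field with an action of $G$ by $\D$-automorphisms, in the language with a function symbol for each element of $G$. If $\D\neq\emptyset$ the characteristic is zero. If $\D=\emptyset$ it may be prescribed arbitrarily or left unspecified.

\begin{theorem}\label{main}
Let $G$ be any group. The theory of $G$-fields has a model companion if and only if one of the following holds.
\begin{enumerate}
\item $G$ is locally free.
\item $G$ is locally finite and, for every prime $p$, it has a normal subgroup $O$ with no element of order $p$ such that $G/O$ either is finite or has a normal Pr\"ufer $p$-subgroup of finite index prime to $p$.
\end{enumerate}
\end{theorem}

\begin{corollary}\label{fg}
If $G$ is finitely generated, the theory of $G$-fields has a model companion if and only if $G$ is free or finite.
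\end{corollary}

The proof of necessity starts, as in \cite{BK24}, from the fact that a model $K$ of the companion has few Galois extensions. We then study $K^\times$ as a $\ZZ G$-module. If $G$ is not locally finite, we show that $K^\times$ is divisible. It follows that certain definable cohomology groups with coefficients in $K^\times$ have bounded size, and so are finite. Restricting to roots of unity then shows that finitely generated subgroups of $G$ have rational cohomological dimension at most one, and Dunwoody's theorem applies.

\smallskip

Derivations extend uniquely to separably algebraic extensions, so for them there is no Galois-theoretic obstruction. Model companions exist both for commuting derivations \cite{McG00} and for derivations subject to no relations \cite{MS14}, and one might expect the same in every intermediate case. This is false. For a finite graph $\Gamma$, let $\DF_\Gamma$ be the theory of fields of characteristic zero with a derivation for each vertex, where adjacent derivations commute. Recall that $\Gamma$ is \emph{chordal} if it has no induced cycle of length at least four.

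\begin{theorem}\label{graph}
The theory $\DF_\Gamma$ has a model companion if and only if $\Gamma$ is chordal.
\end{theorem}

Every $\DF_\Gamma$ is derivation-like with respect to $\ACF_0$. Thus the existence hypothesis in \cite{LSM24} is not automatic, even for four derivations in characteristic zero. When $\Gamma$ is chordal the results of that paper apply and yield a family of stable theories. We prove both theorems in \S\ref{mainresults} and give examples in \S\ref{examples}.

\medskip

\noindent {\bf Conventions.} A group is locally free (locally finite) if all its finitely generated subgroups are free (finite). Modules are left modules unless stated otherwise. We write $\Gal(K)$ for the absolute Galois group, and homomorphisms from profinite groups are continuous. All our theories are inductive, so having a model companion means that the existentially closed models form an elementary class.

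\section{Preliminaries}

We begin with four ways of extending a $G$-field. Part (ii) below, and Lemma~\ref{criterion}, follow the approach of \cite{Sjo05,HK18,BK23}.

\begin{lemma}\label{extend}
Let $K$ be a $G$-field.
\begin{enumerate}
\item [(i)] Let $L\supseteq K$ be a field, without derivations, to which the action of $G$ has been extended. Then $L$ embeds equivariantly over $K$ in a $G$-field extension of $K$.
\item [(ii)] If $H\leq G$, every regular $H$-field extension $L$ of $K$ embeds, as an $H$-field over $K$, in a $G$-field extension of $K$.
\item [(iii)] Let $P\subseteq F$ be $\ZZ G$-modules with $F/P$ torsion-free as an abelian group. Every equivariant homomorphism $u:P\to K^\times$ extends to an equivariant homomorphism $F\to L^\times$ for some $G$-field $L\supseteq K$. If $P=0$, the latter can be taken injective.
\item [(iv)] Let $k$ be the prime field of $K$ and let $P\subseteq F$ be $kG$-modules. Every $kG$-linear map $P\to K$ extends to a $kG$-linear map $F\to L$ for some $G$-field $L\supseteq K$.
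\end{enumerate}
\end{lemma}
\begin{proof}
(i) We may assume $\D\neq\emptyset$. Let $t$ be a transcendence basis of $L/K$, and let $J=L\otimes_{K[t]}K\{t\}$, a polynomial ring over $L$. As $L/K(t)$ is separably algebraic, the derivations of $K\{t\}$ extend uniquely to commuting derivations of $J$. Any $K$-algebra homomorphism $\phi$ from $L$ to a $\D$-algebra over $K$ extends uniquely to a $\D$-homomorphism on $J$. Indeed, send the derivatives of $t$ to those of $\phi(t)$; then $\phi\d$ and $\d\phi$ agree on $K\{t\}$, and hence on $L$. By this universal property $G$ acts on $J$ by $\D$-automorphisms. Take the fraction field.

(ii) For a coset $c\in G/H$, let $L_c$ be the quotient of $c\times L$ by $(gh,a)\sim(g,ha)$ for $h\in H$. It is a $\D$-field isomorphic to $L$, and it is a regular extension of $K$ via $b\mapsto[g,g^{-1}b]$. The maps $[g,a]\mapsto[g'g,a]$ define an action of $G$ on the tensor product over $K$ of all the $L_c$, extending the action on $K$. By regularity this $\D$-ring is a domain.

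(iii) By (i) we may ignore derivations here and in (iv). The pushout of $u$ and $P\subseteq F$ is an extension $A$ of $F/P$ by $K^\times$. The group $G$ acts on the ring $K\otimes_{\ZZ[K^\times]}\ZZ[A]$. This ring is graded by $F/P$, and each component is spanned over $K$ by a unit. Since $F/P$ can be ordered, the ring is a domain. It contains $A$, and we take its fraction field.

(iv) The group $G$ acts on $K\otimes_{\Sym_k(P)}\Sym_k(F)$, which is a polynomial ring over $K$.
\end{proof}

A $G$-field is \emph{$G$-closed} if it has no proper algebraic $G$-field extension. Such a field is perfect, as automorphisms extend uniquely to the perfect closure. A $\D$-field is \emph{$\D$-PAC} if it is existentially closed in all its regular $\D$-field extensions. When $\D=\emptyset$ this is the usual notion of a PAC field.

\begin{fact}\label{pac} \
\begin{enumerate}
\item [(i)] \cite[Chapter 11]{FJ08} PAC fields form an elementary class, and their absolute Galois groups are projective.
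\item [(ii)] \cite{LST24,HLS22} In characteristic zero, $\D$-PAC fields form an elementary class, and their underlying fields are PAC.
\end{enumerate}
\end{fact}

\begin{lemma}\label{criterion}
Let $K$ be a $G$-field.
\begin{enumerate}
\item $K$ is existentially closed if and only if it is $G$-closed and, for every finitely generated $H\leq G$, it is existentially closed in all its regular $H$-field extensions. In this case $G$ acts faithfully.
\item If $H\leq G$ is finite and acts faithfully, the condition on $H$ in {\rm (1)} holds if and only if $K^H$ is $\D$-PAC.
\item Suppose $K$ is $G$-closed and $f\in K[X]$ has no root in $K$. Then, for some finitely generated $H\leq G$, $f$ has no root in any $H$-field extension of $K$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) The conditions are necessary by Lemma~\ref{extend}(ii). Conversely, every $G$-field extension of a $G$-closed field is regular, because the relative algebraic closure is a $G$-subfield; and a formula mentions only finitely many elements of $G$. For faithfulness, apply Lemma~\ref{extend}(i) to $K(x_g:g\in G)$.

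(2) By Galois descent, the regular $H$-field extensions of $K$ are the fields $K\otimes_{K^H}F$ with $F$ a regular $\D$-field extension of $K^H$. Taking coordinates in a basis of $K/K^H$ shows that $K$ is existentially closed in $K\otimes_{K^H}F$ exactly when $K^H$ is so in $F$.

(3) Otherwise, by compactness, $f$ has a root in a $G$-field extension of $K$. But $K$ is relatively algebraically closed in any such extension.
\end{proof}

A surjection $E\to H$ of finite groups is a \emph{Frattini extension} if no proper subgroup of $E$ maps onto $H$.

\begin{lemma}\label{frattini}
Suppose a finite group $H$ acts faithfully on a perfect field $K$ and $K^H$ is PAC. Let $E\to H$ be a Frattini extension with kernel $A$. Then there is a homomorphism $\rho:\Gal(K^H)\to E$ over $H$. It satisfies $\rho(\Gal(K'))=A$ for every algebraic $H$-field extension $K'$ of $K$, including $K$ itself.
\end{lemma}
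\begin{proof}
Projectivity gives $\rho$. The subgroup $\Gal(K'^H)$ maps onto $H$ with kernel $\Gal(K')$. Hence it maps onto $E$, and this kernel maps onto $A$.
\end{proof}

We next collect what we need from differential algebra in characteristic zero; see \cite{Kol73}. Rankings are arbitrary. If $\Lambda$ is a characteristic set of a prime $\D$-ideal of $K\{x\}$, this ideal is $P(\Lambda)=[\Lambda]:H_\Lambda^\infty$, where $H_\Lambda$ is the product of the initials and separants.

\begin{fact}\label{rosenfeld} \cite[IV.9, Lemma 2]{Kol73}
An autoreduced set $\Lambda$ is a characteristic set of a prime $\D$-ideal if and only if it is coherent and $(\Lambda):H_\Lambda^\infty$ is a prime ideal with no nonzero element reduced with respect to $\Lambda$.
\end{fact}

\begin{definition}
Consider finitely many $\D$-polynomials over an algebraically closed $\D$-field $K$, and let $c$ be the tuple of their nonzero coefficients. A statement about these polynomials is \emph{certified} if there is a formula $\chi$, true of $c$, such that the statement holds whenever $c$ is replaced by a realisation of $\chi$ in any algebraically closed $\D$-field. We call $\chi$ a \emph{certificate}.
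\end{definition}

Part (1) of the next lemma is known for the standard ranking; see \cite{Tre05,HKM12}. For $\D'\subseteq\D$ and a subtuple $x'$ of $x$, we write $K\{x'\}_{\D'}$ for the ring of $\D'$-polynomials in $x'$.

\begin{lemma}\label{certify}
Each of the following statements is certified whenever it is true.
\begin{enumerate}
\item $\Lambda$ is a characteristic set of a prime $\D$-ideal.
\item $\Lambda$ is as in {\rm (1)} and $f\in P(\Lambda)$; likewise with $f\notin P(\Lambda)$.
\item $\Lambda$ is as in {\rm (1)} and $\Lambda'$ is a characteristic set of the $\D'$-ideal $P(\Lambda)\cap K\{x'\}_{\D'}$.
\end{enumerate}
\end{lemma}
\begin{proof}
We require the coefficients to be nonzero, so that leaders, degrees and reducedness are preserved. We may use auxiliary polynomials by quantifying existentially over their coefficients.

(1) We use Fact~\ref{rosenfeld}. Coherence is witnessed by finitely many polynomial identities. Let $W$ be the variety $\Lambda=0$, $H_\Lambda\neq0$ in the finitely many derivatives that occur in $\Lambda$. It is \'etale over the affine space of the non-leaders. So the remaining condition says that $W$ is irreducible and that its degree over this space is the product of the degrees of the elements of $\Lambda$ in their leaders. This is first-order in algebraically closed fields.

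(2) Ritt reduction gives an identity expressing $hf\equiv r\pmod{[\Lambda]}$, where $h$ is a product of initials and separants and $r$ is reduced. We have $f\in P(\Lambda)$ if and only if $r=0$.

(3) First, an equality $P(\Lambda)=P(\Sigma)$ is certified, even if the two rankings differ. Indeed, $\Lambda\subseteq P(\Sigma)$ and $H_\Lambda\notin P(\Sigma)$ imply $P(\Lambda)\subseteq P(\Sigma)$, and symmetrically, so (2) applies.

Now define the weight of $\theta x_i$ to be the order of $\theta$ in $\D\setminus\D'$, plus one if $x_i\notin x'$. Rank derivatives by weight, breaking ties by the standard ranking. The derivatives of weight zero generate $K\{x'\}_{\D'}$. Let $\Sigma$ be a characteristic set of $P(\Lambda)$ for this ranking and put $\Sigma'=\Sigma\cap K\{x'\}_{\D'}$. An element of $K\{x'\}_{\D'}$ that is reduced with respect to $\Sigma'$ is reduced with respect to $\Sigma$. Hence $\Sigma'$ is a characteristic set of $P(\Sigma)\cap K\{x'\}_{\D'}$, and this remains so whenever the coefficients of $\Sigma$ satisfy a certificate for (1). It therefore suffices to certify $P(\Lambda)=P(\Sigma)$ and $P(\Lambda')=P(\Sigma')$.
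\end{proof}

Finally, we recall three classical results. A \emph{clique} is a possibly empty set of pairwise adjacent vertices. A vertex is \emph{simplicial} if its neighbours form a clique. For a finite graph $\Gamma$, let $R_\Gamma$ be the graded associative $\QQ$-algebra with a generator $\d_v$ of degree one for each vertex and a relation $\d_u\d_v=\d_v\d_u$ for each edge.

\begin{fact}\label{classical} \
\begin{enumerate}
\item [(i)] \cite{Dun79} If the augmentation ideal of $\QQ H$ is projective, then $H$ acts on a tree with finite stabilisers. In particular, if $H$ is also torsion-free, it is free.
\item [(ii)] \cite{Dir61} A finite chordal graph that is not complete has two non-adjacent simplicial vertices.
\item [(iii)] \cite{CF69} The Hilbert series of $R_\Gamma$ is the reciprocal of $\sum_C(-t)^{|C|}$, where $C$ ranges over the cliques of $\Gamma$.
\end{enumerate}
\end{fact}

\section{Main results}\label{mainresults}

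\subsection{Group actions: necessity}

Suppose that the theory of $G$-fields has a model companion, and put $\lambda=2^{|G|+\aleph_0}$. Take a $\lambda^{++}$-saturated model of the companion that extends the algebraic closure of a prime field with the trivial action. By Lemma~\ref{extend}(i), it remains existentially closed when the derivations are forgotten. We may therefore work throughout this subsection under the following assumption.

\begin{assumption}
We have $\D=\emptyset$, and $K$ is a $\lambda^{++}$-saturated existentially closed $G$-field. It contains the algebraic closure of its prime field, and $G$ fixes that subfield pointwise.
\end{assumption}

For a prime $p$, let $V_p=\Hom(\Gal(K),\FF_p)$. The group $G$ acts on $V_p$ through conjugation by lifts to $K^{\alg}$. By Kummer and Artin--Schreier theory, $V_p$ is equivariantly isomorphic to $K^\times/K^{\times p}$ if $p\neq\operatorname{char}K$, and to $K/\{a^p-a:a\in K\}$ otherwise.

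\begin{lemma}\label{finite}
For every prime $p$, the group $V_p$ is finite.
\end{lemma}
\begin{proof}
Choosing a lift of each element of $G$ gives an action on $K^{\alg}$ of the free group on the set $G$. Let $N$ be the kernel of the map from this free group onto $G$. The fixed field of $N$ is an algebraic $G$-field extension of $K$, so it equals $K$. Thus $N$ has dense image in $\Gal(K)$, and $|V_p|\leq\lambda$. As $V_p$ is an interpretable set, saturation implies that it is finite.
\end{proof}

We first treat groups that are not locally finite.

\begin{lemma}\label{divisible}
If $G$ is not locally finite, then $K^\times$ is divisible and $G$ is torsion-free.
\end{lemma}
\begin{proof}
We show that $V_p=0$ for every $p$. Let $H\leq G$ be infinite and finitely generated. By Lemma~\ref{finite}, after passing to a subgroup of finite index, we may assume that $H$ acts trivially on $V_p$. Let $s_1,\dots,s_n$ generate $H$, and consider
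$$\ZZ G\to(\ZZ G)^n,\qquad r\mapsto\big(r(s_1-1),\dots,r(s_n-1)\big).$$
An element of the kernel has finite support invariant under right multiplication by $H$, so it is zero. For the same reason the map is injective modulo every prime, and hence its cokernel is torsion-free. By Lemma~\ref{extend}(iii) and existential closedness, every element of $K^\times$ has the form $\prod_is_i(x_i)/x_i$ with $x_i\in K^\times$. Similarly, by Lemma~\ref{extend}(iv), every element of $K$ has the form $\sum_i(s_i(x_i)-x_i)$. As $H$ acts trivially on $V_p$, we get $V_p=0$. Since $K$ is perfect, $K^\times$ is divisible.

Suppose $g\in G$ has prime order $p$. The action is faithful, so $K$ is cyclic of degree $p$ over the fixed field of $g$. That field contains all roots of unity. By Kummer theory, or Artin--Schreier--Witt theory when $p=\operatorname{char}K$, the extension embeds in a cyclic one of degree $p^2$. This contradicts $V_p=0$.
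\end{proof}

If $F$ is a free $\ZZ G$-module of finite rank $n$, we identify $\Hom_G(F,K^\times)$ with $(K^\times)^n$. Maps between such modules induce definable homomorphisms. The next lemma is the main step.

\begin{lemma}\label{syzygy}
Assume $K^\times$ is divisible. Every map $\alpha:F_1\to F_0$ of finitely generated free $\ZZ G$-modules extends to a complex $F_2\to F_1\to F_0$ of such modules with the following properties:
\begin{enumerate}
\item the complex $\Hom_G(F_\bullet,K^\times)$ has finite cohomology in degree one;
\item the complex $\QQ\otimes F_\bullet$ is exact in degree one.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $Y=\ker\alpha$. Let $B$ be the image of $\Hom_G(F_0,K^\times)$ in $\Hom_G(F_1,K^\times)$, a definable subgroup. For a submodule $Y'\subseteq Y$, let $Z(Y')$ be the subgroup of homomorphisms that are trivial on $Y'$. It contains $B$, and it is definable if $Y'$ is finitely generated.

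\medskip

\textbf{Claim.} The index of $B$ in $Z(Y)$ is at most $\lambda$.\\
\noindent\textit{Proof of claim.} Put $P=\alpha(F_1)$ and let $\bar P/P$ be the torsion subgroup of $F_0/P$. An element $v\in Z(Y)$ is an equivariant homomorphism $P\to K^\times$. By divisibility it extends to a homomorphism of abelian groups $\bar v:\bar P\to K^\times$. Define
$$c_v(g,m)=g(\bar v(m))/\bar v(gm)\qquad(g\in G,\ m\in\bar P).$$
This is a homomorphism in $m$ that is trivial on $P$, so its values are roots of unity. There are therefore at most $\lambda$ possibilities for $c_v$. If $c_v=c_w$, then $\bar v/\bar w$ is equivariant. Since $F_0/\bar P$ is torsion-free, Lemma~\ref{extend}(iii) extends it to $F_0$, with values in a $G$-field extension of $K$. Membership in $B$ is an existential condition, so $v/w\in B$.

\medskip

Suppose $Z(Y')/B$ were infinite for every finitely generated $Y'\subseteq Y$. By saturation there would be $\lambda^+$ elements of $Z(Y)$ that are distinct modulo $B$, contrary to the claim. So $Z(Y')/B$ has finite order $e$ for some finitely generated $Y'$. Mapping a finitely generated free module $F_2$ onto $Y'$ gives (1).

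For (2), let $M$ be $F_1/Y'$ modulo torsion. By Lemma~\ref{extend}(iii), $M$ embeds equivariantly in $L^\times$ for some $G$-field $L\supseteq K$. As $K$ is existentially closed, we may take $L$ to be an elementary extension. The composite $v:F_1\to M\to L^\times$ lies in $Z(Y')(L)$. Hence $v^e\in B(L)$, and so $v^e$ is trivial on $Y$. Thus $Y$ has trivial image in $M$; that is, $Y/Y'$ is torsion.
\end{proof}

\begin{theorem}\label{necfree}
If $G$ is not locally finite, then it is locally free.
\end{theorem}
\begin{proof}
By Lemma~\ref{divisible}, $K^\times$ is divisible and $G$ is torsion-free. Let $M$ be a finitely presented $\QQ G$-module. Clearing denominators in a presentation and applying Lemma~\ref{syzygy} twice, we obtain a complex
$$F_3\to F_2\to F_1\to F_0$$
of finitely generated free $\ZZ G$-modules. The complex $\QQ\otimes F_\bullet$ is the beginning of a resolution of $M$, and $\Hom_G(F_\bullet,K^\times)$ has finite cohomology in degrees one and two. Write $\partial$ for the differential of the latter, and $\mu\subset K^\times$ for the group of roots of unity.

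\medskip

\textbf{Claim.} The map $H^2(\Hom_G(F_\bullet,\mu))\to H^2(\Hom_G(F_\bullet,K^\times))$ is injective.\\
\noindent\textit{Proof of claim.} Suppose $\zeta=\partial v$, where $\zeta$ is a tuple of roots of unity. Some power of $v$ is a cocycle. By finiteness in degree one, $v^n=\partial w$ for some $n>0$ and some $w$. By divisibility, $w=u^n$ for some $u$. Then $v/\partial u$ is a tuple of roots of unity, and $\zeta=\partial(v/\partial u)$.

\medskip

Since $\mu$ is divisible and $G$ acts trivially on it,
$$H^2(\Hom_G(F_\bullet,\mu))=\Hom\big(H_2(\ZZ\otimes_{\ZZ G}F_\bullet),\mu\big).$$
This group is finite by the claim, while $\mu$ is infinite. So the finitely generated abelian group $H_2(\ZZ\otimes_{\ZZ G}F_\bullet)$ has rank zero. Tensoring with $\QQ$ gives $H_2(G,M)=0$. Homology commutes with filtered colimits, so this holds for every $\QQ G$-module $M$.

Now let $H\leq G$ be generated by $s_1,\dots,s_n$, and let $I$ be the augmentation ideal of $\QQ H$. By Shapiro's lemma, $\Tor_1^{\QQ H}(I,M)=H_2(H,M)=0$ for every $\QQ H$-module $M$. So $I$ is flat as a right module and, by inversion in $H$, as a left module. Let $Y$ be the kernel of the surjection $(\QQ H)^n\to I$ given by the elements $s_i-1$. The corresponding kernel over $\QQ G$ is $\QQ G\otimes_{\QQ H}Y$, and it is finitely generated by Lemma~\ref{syzygy}(2). As $\QQ G$ is free over $\QQ H$, the module $Y$ is finitely generated. Thus $I$ is flat and finitely presented, hence projective. By Fact~\ref{classical}(i), $H$ is free.
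\end{proof}

We now turn to locally finite groups. The argument is related to the study of Frattini modules by Griess and Schmid \cite{GS78}.

\begin{theorem}\label{necfinite}
If $G$ is locally finite, then it satisfies condition {\rm (2)} of Theorem~\ref{main}.
\end{theorem}
\begin{proof}
Fix $p$. Let $d=\dim V_p$ and let $C$ be the kernel of the action of $G$ on $V_p$. By Lemma~\ref{finite}, $d$ is finite and $C$ has finite index. Let $H\leq G$ be finite and let $E\to H$ be a Frattini extension whose kernel $A$ is an elementary abelian $p$-group. By Lemmas~\ref{criterion} and~\ref{frattini}, the dual of $A$ embeds $H$-equivariantly in $V_p$. Hence
\begin{equation}\label{bound}
\dim A\leq d,\qquad\text{and $A$ is central in $E$ if $H\leq C$.}
\end{equation}

Let $P\leq G$ be a finite $p$-group, and write $P=F/N$ with $F$ free of the least possible rank $r$. By the Burnside basis theorem, $F/N^p[N,N]\to P$ is a Frattini extension. By Schreier's formula its kernel has dimension $1+|P|(r-1)$. Thus every non-cyclic finite $p$-subgroup of $G$ has order less than $d$.

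\medskip

\textbf{Claim 1.} Every finite $p$-subgroup of $C$ is cyclic.\\
\noindent\textit{Proof of claim.} Otherwise $C$ has a subgroup $P$ isomorphic to $(\ZZ/p)^2$ or, when $p=2$, to the quaternion group of order eight. Each of these has a presentation with two generators and at most three relators. So the kernel of the extension above is generated by three elements as a module. It is central by \eqref{bound}, so it has dimension at most three. But its dimension is $|P|+1\geq5$.

\medskip

\textbf{Claim 2.} Every finite $H\leq C$ has a normal $p$-complement.\\
\noindent\textit{Proof of claim.} Let $P$ be a Sylow $p$-subgroup of $H$; it is cyclic. If the claim fails then, by Burnside's transfer theorem, some $g\in H$ of order prime to $p$ normalises $P$ without centralising it. Such a $g$ acts nontrivially on the subgroup $\ZZ/p$ of $P$. Lift this action to an action of $\langle g\rangle$ on $\ZZ/p^2$. Then
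$$\ZZ/p^2\rtimes\langle g\rangle\to\ZZ/p\rtimes\langle g\rangle$$
is a Frattini extension whose kernel is not central, contradicting \eqref{bound}.

\medskip

By Claim 2, the elements of $C$ of order prime to $p$ form a subgroup $O$, and it is normal in $G$. By Claim 1, $C/O$ is a locally cyclic $p$-group. If it is finite, so is $G/O$, and we are done.

Otherwise $C/O$ is a Pr\"ufer group, and $G$ has arbitrarily large finite $p$-subgroups. By Sylow's theorem, each finite $p$-subgroup of $G$ then lies in one of order at least $d$, and so is cyclic. The same holds in $G/O$. Given a $p$-element $x\in G/O$, take a finite subgroup $Z\leq C/O$ whose order is at least that of $x$. As $Z$ is normal, $\langle x\rangle Z$ is a finite $p$-group. It is therefore cyclic, and $x\in Z$. Hence the index of $C/O$ in $G/O$ is prime to $p$.
\end{proof}

\subsection{Group actions: sufficiency}

We allow $\D$ to be nonempty again.

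\begin{theorem}\label{suffree}
If $G$ is locally free, the theory of $G$-fields has a model companion.
\end{theorem}
\begin{proof}
An action of a free group extends to the algebraic closure. So, by Lemma~\ref{criterion}(3), existentially closed $G$-fields are algebraically closed. By Lemma~\ref{criterion}(1), a $G$-field is then existentially closed if and only if it is an existentially closed $H$-field for every finitely generated $H\leq G$. We may therefore assume that $G$ is free on $\sigma_1,\dots,\sigma_n$.

For $\D=\emptyset$ this case is known \cite{Sjo05}. For $\D\neq\emptyset$ we use characteristic sets, as was done for $n=1$ in \cite{LS16}. After adding variables, every system of equations and inequations over a $G$-field $K$ takes the form
$$f(x,\sigma_1x,\dots,\sigma_nx)=0,$$
where $f$ is a finite tuple from $K\{x_0,\dots,x_n\}$ and the $x_i$ are tuples of the same length. Let $K$ be algebraically closed. We claim that the system is solvable in an extension if and only if there are characteristic sets $\Lambda,\Lambda_0,\dots,\Lambda_n$ of prime $\D$-ideals such that
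\begin{equation}\label{data}
f\subseteq P(\Lambda),\qquad P(\Lambda_i)=P(\Lambda)\cap K\{x_i\}\ \ (i\geq0),\qquad\Lambda_i=\Lambda_0^{\sigma_i}\ \ (i\geq1).
\end{equation}
Here $\sigma_i$ is applied to the coefficients and $x_0$ is renamed $x_i$. Given a solution $a$, take $P(\Lambda)$ to be the ideal of $(a,\sigma_1a,\dots,\sigma_na)$. Conversely, take a generic zero $(a_0,\dots,a_n)$ of $P(\Lambda)$ in a sufficiently saturated and homogeneous differentially closed field. Each $\sigma_i$ extends to an isomorphism $K\langle a_0\rangle\to K\langle a_i\rangle$ sending $a_0$ to $a_i$, and then to an automorphism of the large field. As $G$ is free, this defines an action.

By Lemma~\ref{certify}, the data in \eqref{data} satisfy a formula that implies the same conditions in every algebraically closed $G$-field. Take as axioms that $K$ is an algebraically closed $G$-field and, for each such formula, that the system $f=0$ has a solution whenever the formula holds. By the claim, the models are exactly the existentially closed $G$-fields.
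\end{proof}

For a locally finite group $G$, let $d_p$ be the supremum of $\dim A$ over all Frattini extensions of finite subgroups of $G$ whose kernel $A$ is an elementary abelian $p$-group.

\begin{lemma}\label{dp}
If $G$ satisfies condition {\rm (2)} of Theorem~\ref{main}, every $d_p$ is finite.
\end{lemma}
\begin{proof}
Let $E\to H$ be such an extension, and let $O$ be as in the condition. By the Schur--Zassenhaus theorem, $A$ has a complement $O'$ in the preimage of $H\cap O$, unique up to conjugacy. So the normaliser of $O'$ maps onto $H$, and $O'$ is normal in $E$. Dividing by $O'$, we may assume that $H$ is a subgroup of $G/O$.

If $G/O$ has finite order $b$, then $E$ is generated by at most $b$ elements and $A$ has index at most $b$. Hence $\dim A\leq b^2$.

Otherwise $H$ has a normal cyclic Sylow $p$-subgroup. Its preimage $P$ has a complement $Q$ in $E$. Let $\Phi(P)$ be the Frattini subgroup. By Maschke's theorem, the image of $A$ in $P/\Phi(P)$ has a $Q$-invariant complement $W/\Phi(P)$. The subgroup $WQ$ maps onto $H$, so $W=P$ and $A\leq\Phi(P)$. As $P/A$ is cyclic, so is $P$, and $\dim A\leq1$.
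\end{proof}

\begin{theorem}\label{suffinite}
Suppose $G$ satisfies condition {\rm (2)} of Theorem~\ref{main}. A $G$-field $K$ is existentially closed if and only if
\begin{enumerate}
\item [(a)] $K$ is perfect and $G$ acts faithfully;
\item [(b)] $K^H$ is $\D$-PAC for every finite $H\leq G$; and
\item [(c)] the Galois group $Q$ of every finite Galois extension of $K$ is nilpotent, and $\dim Q/Q^p[Q,Q]\leq d_p$ for every prime $p$.
\end{enumerate}
These conditions are first-order, so the theory of $G$-fields has a model companion.
\end{theorem}
\begin{proof}
The conditions are first-order by Fact~\ref{pac}, and because one sentence expresses that a given finite group is not a Galois group over $K$. By Lemma~\ref{criterion}, it suffices to prove, assuming (a) and (b), that $K$ is $G$-closed if and only if (c) holds. Put $N=\Gal(K)$.

Suppose $K$ is $G$-closed, and let $L/K$ be finite Galois with group $Q$. Choose a primitive element for each intermediate field other than $K$, and let $f$ be the product of their minimal polynomials. By Lemma~\ref{criterion}(3), there is a finite $H\leq G$ such that $f$ has no root in any $H$-field extension of $K$. Let $S$ be a minimal closed subgroup of $\Gal(K^H)$ that maps onto $H$, and put $N'=S\cap N$. The fixed field of $N'$ is an $H$-field extension of $K$, so it meets $L$ in $K$. Hence $N'$ maps onto $Q$. By minimality, $S$ is topologically finitely generated and $N'$ lies in its Frattini subgroup, which is pronilpotent. Moreover, $S/N'^p[N',N']\to H$ is a Frattini extension of finite groups, so its kernel has dimension at most $d_p$. This proves (c).

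Conversely, assume (c), and let $K'$ be an algebraic $G$-field extension of $K$. Fix $p$. By Lemma~\ref{dp}, there is a Frattini extension of a finite subgroup of $G$ whose kernel $A$ is elementary abelian of dimension exactly $d_p$. Lemma~\ref{frattini} gives a surjection $N\to A$ that remains surjective on $\Gal(K')$. By (c), it identifies $A$ with the largest elementary abelian $p$-quotient of $N$. So $\Gal(K')$ lies in no open normal subgroup of $N$ of prime index. As $N$ is pronilpotent, all its maximal open subgroups are of this kind. Thus $\Gal(K')=N$ and $K'=K$.
\end{proof}

Theorems~\ref{necfree}, \ref{necfinite}, \ref{suffree} and~\ref{suffinite} together prove Theorem~\ref{main}. Every finite group satisfies condition (2) with $O$ trivial, so Corollary~\ref{fg} follows.

\subsection{Partially commuting derivations}

Fix a finite graph $\Gamma$. For a set $S$ of vertices, an \emph{$S$-field} is a field of characteristic zero with derivations $(\d_v)_{v\in S}$ such that adjacent ones commute.

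The obstruction to a model companion is already visible in linear equations, as in the work of Eklof and Sabbagh on modules \cite{ES71}. Chordal graphs play the same role in Droms' characterisation of coherent graph groups \cite{Dro87}, and the ideal used below is the analogue of a Bestvina--Brady kernel \cite{BB97}.

\begin{theorem}\label{nonchordal}
If $\Gamma$ is not chordal, then $\DF_\Gamma$ has no model companion.
\end{theorem}
\begin{proof}
Suppose it has one, and put $R=R_\Gamma$. For every $R$-module $M$, the $\d_v$ extend to derivations of $\Sym_\QQ(M)$, and the fraction field is a model of $\DF_\Gamma$. We first show that every finitely generated left ideal $I=\sum_{i=1}^nRa_i$ is finitely presented.

Let $Y\subseteq R^n$ be the module of relations among the $a_i$. Let $K$ be existentially closed, and suppose $b\in K^n$ satisfies $\sum_ir_ib_i=0$ for all $r\in Y$. Then $a_i\mapsto b_i$ defines an $R$-linear map $I\to K$. The ring $K\otimes_{\Sym(I)}\Sym(R)$ is a polynomial ring over $K$ in which the system $a_ix=b_i$ has a solution. So the system has a solution in $K$. By compactness, finitely many of the relations imply solvability, and hence imply all the relations, in every model of the companion. Let $Y'$ be the submodule that they generate. Applying this to the generators of $R^n/Y'$ in a model containing $\Sym(R^n/Y')$, we get $Y=Y'$.

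It remains to find a finitely generated left ideal that is not finitely presented. Let $\Gamma'$ be an induced cycle of length $n\geq4$. The algebra $R$ is the enveloping algebra of a Lie algebra, and $R_{\Gamma'}$ is the enveloping algebra of a retract of it. By the Poincar\'e--Birkhoff--Witt theorem, $R$ is free over $R_{\Gamma'}$. So we may assume $\Gamma=\Gamma'$, with generators $\d_i$ for $i\in\ZZ/n$.

Let $I$ be the left ideal generated by the elements $a_i=\d_i-\d_{i+1}$. It contains every $\d_j-\d_i$, and it is two-sided because
$$a_i\d_j=\d_ia_i+a_i(\d_j-\d_i).$$
Thus $R/I=\QQ[z]$, where every $\d_i$ acts as $z$. The presentation of $R$ gives an exact sequence of graded right modules
$$R^n\xrightarrow{\ \beta\ }R^n\to R\to\QQ\to0,\qquad\beta(e_i)=e_i\d_{i+1}-e_{i+1}\d_i,$$
whose free modules are generated in degrees two, one and zero. By Fact~\ref{classical}(iii), the Hilbert series of $R$ is $(1-nt+nt^2)^{-1}$, so $\beta$ is injective. On tensoring with $\QQ[z]$, the map $\beta$ becomes $e_i\mapsto z(e_i-e_{i+1})$. Its kernel $\Tor_2^R(\QQ,R/I)$ is isomorphic to $\QQ[z]$. This would be finite-dimensional if $I$ were finitely presented.
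\end{proof}

For the converse we glue along cliques. Given $S\subseteq S'$, write $E(S,S')$ for the following statement: if $L$ is an $S'$-field and $M$ is an $S$-field extension of $L$, then some $S'$-field extends both the $S'$-field $L$ and the $S$-field $M$.

\begin{lemma}\label{clique}
If $C\subseteq C'$ are cliques, then $E(C,C')$ holds.
\end{lemma}
\begin{proof}
We may assume $C'=C\cup\{v\}$. It suffices to show that if $L\subseteq M$ are $C$-fields and $\d:L\to M$ is a derivation commuting with those in $C$, then $\d$ extends to such a derivation $M\to M'$ for some $C$-field $M'\supseteq M$. We can then iterate and take the union.

The derivations in $C$ act on K\"ahler differentials over $\QQ$ by
$$\d_u(a\,db)=\d_u(a)\,db+a\,d(\d_ub).$$
In characteristic zero, $\Omega=M\otimes_L\Omega_L$ is a subspace of $\Omega_M$. The derivation $\d$ induces an $M$-linear map $\Omega\to M$ commuting with the $\d_u$. So $M\otimes_{\Sym_M(\Omega)}\Sym_M(\Omega_M)$ is a polynomial ring over $M$ carrying commuting derivations $\d_u$. Let $M'$ be its fraction field. The required extension is $a\mapsto1\otimes da$.
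\end{proof}

\begin{lemma}\label{glue}
Let $C=S_1\cap S_2$, and suppose no edge joins $S_1\setminus C$ to $S_2\setminus C$. Assume $E(C,S_1)$ and $E(C,S_2)$. For $i=1,2$, let $L_i$ be an $S_i$-field, and suppose both are $C$-subfields of a $C$-field $M$. Then some $(S_1\cup S_2)$-field extends $M$, $L_1$ and $L_2$ with their respective structures.
\end{lemma}
\begin{proof}
Applying the two hypotheses alternately gives a chain of $C$-fields $M\subseteq M_1\subseteq M_2\subseteq\cdots$ in which $L_1,M_1,M_3,\dots$ is a chain of $S_1$-fields and $L_2,M_2,M_4,\dots$ is a chain of $S_2$-fields. Take the union.
\end{proof}

\begin{lemma}\label{realise}
Suppose $\Gamma$ is chordal, with vertex set $S$.
\begin{enumerate}
\item $E(C,S)$ holds for every clique $C$.
\item Let $K$ be an $S$-field. For each clique $C$, let $P_C\subset K\{x\}_C$ be a prime $C$-ideal, and suppose that
\begin{equation}\label{compatible}
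P_C=P_{C'}\cap K\{x\}_C\quad\text{whenever }C\subseteq C'.
\end{equation}
Then some $S$-field extension of $K$ contains a tuple $a$ whose $C$-ideal over $K$ is $P_C$ for every $C$.
\end{enumerate}
\end{lemma}
\begin{proof}
We argue by induction on $|S|$. If $S$ is a clique, (1) is Lemma~\ref{clique}, and for (2) we take a generic zero of $P_S$. Otherwise, for a simplicial vertex $v$, let $S_1=S\setminus\{v\}$ and let $S_2$ be the clique consisting of $v$ and its neighbours. By induction and Lemma~\ref{clique}, the sets $S_1,S_2$ satisfy the hypotheses of Lemma~\ref{glue}.

(1) By Fact~\ref{classical}(ii), we may choose $v\notin C$. Let $L$ be an $S$-field and $M$ a $C$-field extension of it. By induction, some $S_1$-field $L_1$ extends both. Apply Lemma~\ref{glue} to $L_1$ and $L_2=L$, inside $L_1$.

(2) By induction, some $S_1$-field $L_1\supseteq K$ contains a tuple $a_1$ with the required ideals for all $C\subseteq S_1$. Let $a_2$ be a generic zero of $P_{S_2}$ in an $S_2$-field $L_2\supseteq K$. By \eqref{compatible}, $a_1$ and $a_2$ have the same $(S_1\cap S_2)$-ideal. Fields of characteristic zero with commuting derivations have the amalgamation property. So $L_1$ and $L_2$ embed over $K$ in a common $(S_1\cap S_2)$-field with $a_1=a_2$. Apply Lemma~\ref{glue}, and note that every clique lies in $S_1$ or in $S_2$.
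\end{proof}

\begin{proof}[Proof of Theorem~\ref{graph}]
By Theorem~\ref{nonchordal}, we may assume $\Gamma$ is chordal. Existentially closed models are algebraically closed, since derivations extend uniquely to algebraic extensions. After adding variables, every system of equations and inequations over a model $K$ becomes a finite set of equations $f=0$, where each $f$ lies in $K\{x\}_C$ for some clique $C$. By Lemma~\ref{realise}(2), the system is solvable in an extension if and only if there is a family of prime ideals $P_C$ satisfying \eqref{compatible} and containing the respective equations.

Suppose $K$ is algebraically closed and such a family exists. Choose a characteristic set for each $P_C$. By Lemma~\ref{certify}, the finitely many statements about them just listed are certified. Take as axioms that $K$ is an algebraically closed model of $\DF_\Gamma$ and, for each certificate arising in this way, that the system has a solution whenever the certificate holds. An existentially closed model satisfies these axioms, since a certificate implies solvability in an extension. Conversely, a model of the axioms is existentially closed, since every system solvable in an extension has a certificate.
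\end{proof}

\section{Examples}\label{examples}

\subsection{Groups that are not locally finite}

By Theorem~\ref{main}, there is no model companion once $G$ has a finitely generated subgroup that is neither free nor finite. This recovers Hrushovski's theorem for $\ZZ^2$ and the theorem of \cite{BK24} on virtually free groups. It applies equally to groups with no nontrivial finite quotients, such as Higman's group and all finitely generated infinite simple groups, and to all finitely generated infinite torsion groups. On the other hand, the model companion exists for $\QQ*\QQ$ and for every other directed union of free groups.

\subsection{Locally finite groups}

For a torsion abelian group, condition (2) of Theorem~\ref{main} says that each primary component is finite or Pr\"ufer, which is the criterion of \cite{BK23}. The condition holds for any direct sum of finite groups of pairwise coprime orders. For $\ZZ(p^\infty)\rtimes\ZZ/2$, with the action by inversion, it holds if and only if $p$ is odd. It fails for every infinite simple locally finite group: if $p$ is the order of an element, then $O$ must be trivial.

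\subsection{Derivation-like theories}

We work in the language of fields, with algebraic disjointness as the independence relation on $\ACF_0$.

\begin{proposition}
For every finite graph $\Gamma$, the theory $\DF_\Gamma$ is derivation-like with respect to $\ACF_0$ in the sense of \cite{LSM24}.
\end{proposition}
\begin{proof}
Let $A$ and $B$ be models that are algebraically disjoint over a common substructure $C$, relatively algebraically closed in both. Then they are linearly disjoint over $C$. So each $\d_v$ extends uniquely to the compositum, and to every algebraic extension of it. The commutator of two adjacent derivations is a derivation that vanishes on $A$ and $B$, and hence on these fields.
\end{proof}

By Theorem~\ref{graph}, the cycle of length four therefore gives a derivation-like theory with no model companion. When $\Gamma$ is chordal, write $\DCF_\Gamma$ for the model companion.

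\begin{corollary}
Let $\Gamma$ be chordal. The theory $\DCF_\Gamma$ is complete, stable, and has quantifier elimination. Forking independence is algebraic disjointness of the generated differential fields.
\end{corollary}
\begin{proof}
By \cite[\S3]{LSM24}, these conclusions hold for the model companion of a derivation-like theory over $\ACF_0$ whose models are algebraically closed. Completeness follows from quantifier elimination, as the derivations vanish on $\QQ$.
\end{proof}

For the complete graph on $m$ vertices this is $\DCF_{0,m}$. For a graph with no edges it is the theory of free derivations from \cite{MS14}.

\begin{thebibliography}{99}

\bibitem{BB97} M. Bestvina and N. Brady, \emph{Morse theory and finiteness properties of groups}, Invent. Math. 129 (1997).

\bibitem{BK19} \"O. Beyarslan and P. Kowalski, \emph{Model theory of fields with virtually free group actions}, Proc. Lond. Math. Soc. 118 (2019); corrected in \cite{BK24}.

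\bibitem{BK23} \"O. Beyarslan and P. Kowalski, \emph{Model theory of Galois actions of torsion abelian groups}, J. Inst. Math. Jussieu 22 (2023).

\bibitem{BK24} \"O. Beyarslan and P. Kowalski, \emph{Galois actions of finitely generated groups rarely have model companions}, Bull. Lond. Math. Soc. 56 (2024).

\bibitem{CF69} P. Cartier and D. Foata, \emph{Probl\`emes combinatoires de commutation et r\'earrangements}, Lecture Notes in Math. 85, Springer, 1969.

\bibitem{CH99} Z. Chatzidakis and E. Hrushovski, \emph{Model theory of difference fields}, Trans. Amer. Math. Soc. 351 (1999).

\bibitem{CP98} Z. Chatzidakis and A. Pillay, \emph{Generic structures and simple theories}, Ann. Pure Appl. Logic 95 (1998).

\bibitem{Dir61} G. A. Dirac, \emph{On rigid circuit graphs}, Abh. Math. Sem. Univ. Hamburg 25 (1961).

\bibitem{Dro87} C. Droms, \emph{Graph groups, coherence, and three-manifolds}, J. Algebra 106 (1987).

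\bibitem{Dun79} M. J. Dunwoody, \emph{Accessibility and groups of cohomological dimension one}, Proc. London Math. Soc. 38 (1979).

\bibitem{ES71} P. Eklof and G. Sabbagh, \emph{Model-completions and modules}, Ann. Math. Logic 2 (1971).

\bibitem{FJ08} M. Fried and M. Jarden, \emph{Field Arithmetic}, third edition, Springer, 2008.

\bibitem{GS78} R. L. Griess and P. Schmid, \emph{The Frattini module}, Arch. Math. 30 (1978).

\bibitem{HKM12} M. Harrison-Trainor, J. Klys and R. Moosa, \emph{Nonstandard methods for bounds in differential polynomial rings}, J. Algebra 360 (2012).

\bibitem{Hof19} D. M. Hoffmann, \emph{Model theoretic dynamics in Galois fashion}, Ann. Pure Appl. Logic 170 (2019).

\bibitem{HK18} D. M. Hoffmann and P. Kowalski, \emph{Existentially closed fields with finite group actions}, J. Math. Log. 18 (2018).

\bibitem{HLS22} D. M. Hoffmann and O. Le\'on S\'anchez, \emph{Model theory of differential fields with finite group actions}, J. Math. Log. 22 (2022).

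\bibitem{Kik04} H. Kikyo, \emph{On generic predicates and automorphisms}, RIMS K\^oky\^uroku 1390 (2004).

\bibitem{Kol73} E. R. Kolchin, \emph{Differential Algebra and Algebraic Groups}, Academic Press, 1973.

\bibitem{LS16} O. Le\'on S\'anchez, \emph{On the model companion of partial differential fields with an automorphism}, Israel J. Math. 212 (2016).

\bibitem{LSM24} O. Le\'on S\'anchez and S. Mohamed, \emph{Neostability transfers in derivation-like theories}, arXiv:2409.11248.

\bibitem{LST24} O. Le\'on S\'anchez and M. Tressl, \emph{Differentially large fields}, Algebra Number Theory 18 (2024).

\bibitem{McG00} T. McGrail, \emph{The model theory of differential fields with finitely many commuting derivations}, J. Symbolic Logic 65 (2000).

\bibitem{Med15} A. Medvedev, \emph{$\QQ$ACFA}, preprint, 2015.

\bibitem{MS14} R. Moosa and T. Scanlon, \emph{Model theory of fields with free operators in characteristic zero}, J. Math. Log. 14 (2014).

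\bibitem{Sjo05} N. Sj\"ogren, \emph{The model theory of fields with a group action}, Research Reports in Mathematics, Stockholm University, 2005.

\bibitem{Tre05} M. Tressl, \emph{The uniform companion for large differential fields of characteristic $0$}, Trans. Amer. Math. Soc. 357 (2005).

\end{thebibliography}

\end{document}
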